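\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\newtheorem{rem}[prop]{\it Remark}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
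\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{On positivity of the CM height of K\"ahler--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the positivity of the CM line bundle when the base curve is replaced by a ring of algebraic integers. We prove that the Faltings height of a Calabi--Yau manifold $X\subseteq \bP^N$ of dimension $n$ is at least $-\frac94n-\frac12\log\deg X$. This is an analogue of Bost's inequality for abelian varieties, and the linear order in $n$ is optimal. For a canonically polarized manifold, we bound the height of every algebraic point from below, explicitly, in terms of the CM height.

The main tool is a pointwise estimate for Wronskians of high order, in which the metric enters only through an upper bound on its volume form.
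\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $F$ is a number field and $X$ is a smooth, projective, geometrically connected variety over $F$ of dimension $n\ge 1$.

\subsection{Positivity of the CM height}

The CM line bundle is the natural polarization on moduli spaces of K\"ahler--Einstein varieties. It is ample in the canonically polarized case by \cite{PX17}, and in the Fano case by \cite{CP21,XZ20,LXZ22}. For Calabi--Yau varieties it is a multiple of the Hodge bundle. In the Fano case, the proof studies the Harder--Narasimhan filtration of a family over a curve. The filtration shows that the CM degree is non-negative. It also gives a \emph{nef threshold}: possibly after twisting the family, the relative anticanonical class becomes nef once a controlled multiple of the CM class is added \cite[\S\S4--5]{XZ20}.

Over a number field, the CM degree becomes the modular height of Odaka \cite{Oda18}, which we call the CM height. Non-negativity should now hold up to an archimedean constant, and the problem is to determine how this constant depends on $X$. The model result is Bost's inequality \cite{Bos96} (see also \cite{GR14})
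\begin{equation}\label{e-bost}
\hF(A)\ge -\tfrac12\log(2\pi^2)\cdot \dim A
\end{equation}
for the stable Faltings height of an abelian variety. Andreasson and Berman \cite{AB} have conjectured a sharp bound for K-semistable Fano varieties, and the arithmetic theory is among the directions raised in \cite{XZ26}. The proof of \eqref{e-bost} uses theta functions. The geometric proofs use the semipositivity of direct images, which comes from Hodge theory. Neither method applies to a general arithmetic variety.

Our first result is an inequality of the same shape as \eqref{e-bost} for all Calabi--Yau manifolds. Suppose that $\omega_X\cong\cO_X$. If $\cX$ is a normal projective model of $X$ over $\cO_F$, we give the invertible module $H^0(\cX,\omega_{\cX/\cO_F})$ the norms $\|\eta\|_\sigma^2=2^{-n}|\int_{X_\sigma}\eta\wedge\bar\eta|$, and we write $h(\cX)$ for its arithmetic degree divided by $[F:\bQ]$. The \emph{stable Faltings height} $\hF(X)$ is the infimum of $h(\cX)$ over all such models, over all finite extensions of $F$. For an ample line bundle $L$, let $\eps(L)>0$ be the infimum of its Seshadri constants at the geometric points of $X$.

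\begin{thm}\label{t-cy}
Assume that $\omega_X\cong\cO_X$. Then for any ample line bundle $L$ on $X$,
\[
\hF(X)\ge-\frac94\,n-\frac12\log\frac{(L^n)}{\eps(L)^n}.
\]
\end{thm}

The right hand side does not change when $L$ is replaced by a multiple, and nothing is assumed about the reductions of $X$. For comparison, the coefficient in \eqref{e-bost} is $1.49\ldots$

\begin{cor}\label{c-cy}
Assume that $\omega_X\cong\cO_X$.
\begin{enumerate}
\item If $X\subseteq\bP^N$, then $\hF(X)\ge-\frac94n-\frac12\log\deg X$.
\item If $X$ is a complete intersection in a projective space, then $\hF(X)\ge-3n$.
\item For any ample line bundle $L$, we have $\hF(X)\ge-n\log(7n+7)-\frac12\log(L^n)$.
\end{enumerate}
\end{cor}

The Fermat hypersurfaces satisfy $\hF\le-\frac n2\log\pi+O(1)$ (Example \ref{e-fermat}). So the order in $n$ in Theorem \ref{t-cy} and in Corollary \ref{c-cy}(1),(2) cannot be improved.

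Next let $L=\pm K_X$ be ample. Let $\cX$ be a normal projective model with geometrically reduced fibers, such that $\cL=\pm K_{\cX/\cO_F}$ is $\bQ$-Cartier and relatively ample. We give $L$ K\"ahler--Einstein metrics, scaled so that the associated volume forms have total mass one (see \S\ref{ss-models}). Let $h_{\overline\cL}$ be the resulting height function on $X(\overline F)$, and put
\[
\widehat h(\overline\cL)=\frac{(\overline\cL^{\,n+1})}{(n+1)(L^n)[F:\bQ]}.
\]
The normalized CM height is $\widehat h(\overline\cL)$ if $L=K_X$, and $-\widehat h(\overline\cL)$ if $L=-K_X$. Let $T(L)$ be the supremum of $\mult_xD$ over all geometric points $x$ and all effective $D\sim_\bQ L$. It is at most $(L^n)/\eps(L)^{n-1}$. Our second result gives both semipositivity and a nef threshold in the canonically polarized case.

\begin{thm}\label{t-can}
In the above notation, let $L=K_X$ and $0<\eps\le\eps(L)$. Put
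\[
C=\frac94\,n+\frac12\log\frac{(K_X^n)}{\eps^n}+\frac\eps2 .
\]
Then every $x\in X(\overline F)$ satisfies
\[
h_{\overline\cL}(x)+C\ \ge\ \frac{\widehat h(\overline\cL)+C}{1+T(L)}\ \ge\ 0 .
\]
\end{thm}

One can take $\eps=1$ when $K_X$ is globally generated, and $\eps=1/(n^2+2)$ in general by \cite{AS95}. For Fano manifolds we obtain less.

\begin{thm}\label{t-fano}
In the above notation, let $L=-K_X$ and assume that every $X_\sigma$ is K\"ahler--Einstein. Then, with $T=T(L)\ge1$,
\[
\frac1T\,\widehat h(\overline\cL)+\Big(1-\frac1T\Big)\inf_{x\in X(\overline F)}h_{\overline\cL}(x)\ \le\ \frac94\,n+\frac12\log\frac{(L^n)}{\eps(L)^n}.
\]
\end{thm}

\begin{rem}
Theorem \ref{t-fano} falls short of the conjecture in \cite{AB}, which we do not prove. That conjecture bounds $\widehat h(\overline\cL)$ alone. To remove the second term one would have to replace the multiplicities that define $T$ by log canonical thresholds, as is done over function fields in \cite{CP21,XZ20}. Our argument does not achieve this, and it does not treat singular $X$. We also do not know whether the logarithmic term in Theorem \ref{t-cy} is needed.
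\end{rem}

\subsection{The width of the Harder--Narasimhan filtration}

The three theorems come from one inequality. In \S\ref{ss-models} we define a \emph{metrized model of sign $a\in\{-1,0,1\}$}. It consists of a smooth, possibly non-proper, model $\cU$ of $X$ and a metrized line bundle $\cL$ with $\omega_{\cU/\cO_F}\cong\cL^{\otimes a}$. The section ring of $\cL$ is filtered by the size of integral sections. This is the arithmetic counterpart of the Harder--Narasimhan filtration (see \cite{Che10,BC11}), and we denote its extreme slopes by $\lambda_{\min}\le\lambda_{\max}$. For each $\sigma\colon F\to\bC$, let $\rho_\sigma$ be the maximum of the ratio of the Monge--Amp\`ere form to the volume form defined by the metric on $\omega_X$. Put $a_+=\max\{a,0\}$ and
\begin{equation}\label{e-const}
C_a(\eps)=\frac94\,n-\frac n2\log\eps+\frac{a_+\eps}{2}.
\end{equation}

\begin{thm}\label{t-hn}
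For any metrized model of sign $a$ and any $0<\eps\le\eps(L)$, we have
\[
\frac{\lambda_{\max}-\lambda_{\min}}{T(L)}\ \le\ a\lambda_{\min}+C_a(\eps)+\frac1{2[F:\bQ]}\sum_\sigma\log\rho_\sigma .
\]
\end{thm}

For Ricci-flat metrics, the right hand side is the Faltings height of the model plus an explicit constant. So the Faltings height also controls the width of the filtration.

\subsection{Overview of proof}

We compare a lower and an upper bound for the value of one Wronskian at one algebraic point. On curves, the use of Wronskians to prove positivity goes back to Arakelov \cite{Ara71}.

\medskip

\noindent Step 1: We find a point $x$ whose height is nearly $\lambda_{\min}$. For projective models with relatively ample $\cL$, this is a theorem of Zhang \cite{Zha95} (see also \cite{Bal23,KP26}). In the Calabi--Yau case we must discard the fiber components on which the canonical form vanishes, so our models are not proper. In Section \ref{s-small} we give a version of Zhang's induction that works directly with the graded ring.

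\medskip

\noindent Step 2: We choose small sections of $\cL^{\otimes k}$ whose jets of order $\eps k$ at $x$ form a basis. Their Wronskian $W$ is an integral section of a power of $\cL$ that does not vanish at $x$. By Step 1, $W(x)$ cannot be too small.

\medskip

\noindent Step 3: We bound $W(x)$ from above at the archimedean places. This is the main point, and it occupies Section \ref{s-wronsk}. Cauchy's inequality gives a uniform constant only when $\eps$ is small in terms of the metric, which may be very collapsed, and this constant tends to infinity as $\eps\to0$. We therefore apply it to auxiliary Wronskians of small order, formed from sections whose leading exponents are spread far apart. The resulting Vandermonde factor cancels the divergence. In the limit we get a second order differential inequality for the Chebyshev transform of Witt Nystr\"om \cite{WN14}, which we then integrate over a growing family of simplices.

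\section{Preliminaries}

We collect here the definitions and three elementary lemmas.

\subsection{Notation and conventions}

We write $d=[F:\bQ]$. The letter $\sigma$ runs over the $d$ embeddings $F\to\bC$, and $X_\sigma$ is the corresponding complex manifold. For a holomorphic $n$-form $\eta$ we put $|\eta|^2=2^{-n}|\eta\wedge\bar\eta|$. Thus $|\rd z|^2$ is Lebesgue measure, where $\rd z=\rd z_1\wedge\dots\wedge\rd z_n$. If a local frame of a metrized line bundle has squared norm $e^{-\phi}$, the curvature form is $c_1=\frac{i}{2\pi}\partial\bar\partial\phi$.

We write $\one=(1,\dots,1)\in\bZ^n$ and $|y|=y_1+\dots+y_n$ for $y\in\bR^n_{\ge0}$. Let $\Sigma=\{u\in\bR_{\ge0}^n:|u|\le1\}$. The symbol $\bE$ denotes the average over $u\in\Sigma$ for Lebesgue measure.

If $\eps$ is smaller than the Seshadri constant $\eps(L,x)$, then $H^0(X,kL)$ generates the jets of order $\lfloor\eps k\rfloor$ at $x$ for all $k\gg0$ \cite{Dem92}. Counting sections, and intersecting on the blowup of $x$, we get
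\[
\eps(L)\le (L^n)^{1/n}\le T(L)\le (L^n)/\eps(L)^{n-1}.
\]

\subsection{Metrized models}\label{ss-models}

\begin{defn}
Let $a\in\{-1,0,1\}$. A \emph{metrized model of $X$ of sign $a$} consists of:
\begin{enumerate}
\item a smooth, separated, surjective morphism of finite type $\cU\to\Spec\cO_F$ with generic fiber $X$;
\item a line bundle $\cL$ on $\cU$ such that $L=\cL|_X$ is ample;
\item an isomorphism $\omega_{\cU/\cO_F}\cong\cL^{\otimes a}$;
\item smooth metrics of positive curvature on the $L_\sigma$, compatible with complex conjugation.
\end{enumerate}
By (3) and (4), $\omega_{X_\sigma}$ carries a metric. We define a volume form on $X_\sigma$ and a positive number by
\[
\mu_\sigma=\frac{|\rd z|^2}{\|\rd z\|^2},\qquad \rho_\sigma=\max_{X_\sigma}\frac{c_1^n}{\mu_\sigma}.
\]
\end{defn}

The metric is K\"ahler--Einstein exactly when $c_1^n/\mu_\sigma$ is constant. In that case
\begin{equation}\label{e-ke}
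\rho_\sigma=(L^n)/\mu_\sigma(X_\sigma).
\end{equation}

Put $\Lambda_k=H^0(\cU,\cL^{\otimes k})$ and $R_k=H^0(X,kL)$, and let $\Lambda\subseteq R$ be the direct sums over $k\ge0$. We give $\Lambda_k\otimes_\bZ\bR$ the norm $\|s\|=\max_\sigma\|s\|_\sigma$, where $\|s\|_\sigma$ is the supremum norm on $X_\sigma$. These norms are submultiplicative. If $F'/F$ is a finite extension, base change gives a metrized model over $F'$ with section ring $\Lambda\otimes_{\cO_F}\cO_{F'}$.

\begin{defn}
Let $I\subseteq R$ be a homogeneous ideal. We give $(R/I)_k$ the quotient norm, and we call the images of elements of $\Lambda_k$ \emph{integral}. Let $\lambda(R/I)$ be the supremum of all $t$ such that, for every $k\gg0$, the $\bQ$-vector space $(R/I)_k$ is spanned by integral elements of norm at most $e^{-kt}$. We set
\[
\lambda_{\min}=\lambda(R),\qquad
\lambda_{\max}=\sup\Big\{-\frac1k\log\|s\|\ \Big|\ k\ge1,\ 0\ne s\in\Lambda_k\Big\}.
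\]
\end{defn}

Clearly $\lambda(R/I)\ge\lambda_{\min}$ and $\lambda_{\max}\ge\lambda_{\min}$. The next lemma is needed because $\cU$ may not be proper.

\begin{lem}\label{l-finite}
Each $\Lambda_k$ is a finitely generated $\cO_F$-module, and $\lambda_{\min}\in\bR$.
\end{lem}

\begin{proof}
Choose an integer $b\ge1$ such that $\cU[1/b]$ is projective over $\cO_F[1/b]$ and $\cL$ is ample on it. Then there is a finitely generated graded $\cO_F$-subalgebra $\Lambda'\subseteq\Lambda$ with $\Lambda'[1/b]=\Lambda[1/b]$. Since $\Lambda$ is normal, we may assume that $\Lambda'$ is normal.

Let $\fp$ be a prime dividing $b$. Let $w$ be the order of vanishing along a component of the fiber of $\cU$ over $\fp$. The rule $\sum s_k\mapsto\min_k(w(s_k)+k)$ defines a divisorial valuation centered at the maximal ideal $\fm=(\fp,\Lambda'_{>0})$ of $\Lambda'$. The local ring $\Lambda'_\fm$ is normal and excellent, hence analytically irreducible. By the Izumi--Rees theorem \cite{Ree89}, this valuation is at most $C\ord_\fm$ for some constant $C$. As $\fm^{k+1}\cap\Lambda'_k\subseteq\fp\Lambda'_k$, we get $w(s)\le Ck$ for all $s\in\Lambda'_k\setminus\fp\Lambda'_k$. Hence $b^{Ck}\Lambda_k\subseteq\Lambda'_k$ for a suitable integer $C$ and all $k$. This proves the first assertion.

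By the same inclusion and the product formula, an element of $\Lambda_k$ that does not vanish at a fixed closed point of $X$ has norm at least $e^{-C'k}$. So $\lambda_{\min}<\infty$. Finally $\lambda_{\min}>-\infty$, because $R$ is a finitely generated algebra.
\end{proof}

\subsection{Wronskians}\label{ss-wronsk}

For an integer $m\ge1$, put
\[
N=\binom{m+n}{n},\qquad J=\binom{m+n}{n+1}=\frac{Nm}{n+1},\qquad\text{so that}\quad\sum_{\beta\in\bN^n,\ |\beta|\le m}\beta=J\cdot\one .
\]
Since $\cU$ is smooth, the sheaf of principal parts of order $m$ of $\cL^{\otimes k}$ is locally free of rank $N$. Its determinant is $\cL^{\otimes Nk}\otimes\omega_{\cU/\cO_F}^{\otimes J}$. Therefore any $s_1,\dots,s_N\in\Lambda_k$ have a \emph{Wronskian}
\[
W(s_1,\dots,s_N)\in H^0\big(\cU,\cL^{\otimes(Nk+aJ)}\big).
\]
The same construction applies on $X_\sigma$. In local coordinates $z$ and a local frame $e$ of $L$,
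\begin{equation}\label{e-wlocal}
W=\det\Big(\frac{\partial^\beta s_i}{\beta!}\Big)_{i,\ |\beta|\le m}\cdot e^{\otimes Nk}\otimes(\rd z)^{\otimes J}.
\end{equation}
In particular, $W(x)\neq0$ if and only if the $m$-jets of the $s_i$ at $x$ are linearly independent.

We order $\bN^n$ first by total degree and then lexicographically. The \emph{leading term} of a nonzero power series in $z$ is its term of smallest exponent.

\begin{lem}\label{l-leading}
Let $D$ be an $n\times n$ integer matrix with $\det D\ne0$, and let $\alpha^0\in\bZ^n$. For $|\gamma|\le m$, let $s_\gamma$ be a power series with leading term $z^{\alpha_\gamma}$, where $\alpha_\gamma=\alpha^0+D\gamma$. Then the leading term of $\det(\partial^\beta s_\gamma/\beta!)$ is $(\det D)^Jz^{\sum\alpha_\gamma-J\one}$.
\end{lem}

\begin{proof}
The operator $z^\beta\partial^\beta/\beta!$ multiplies $z^\alpha$ by $\binom\alpha\beta$. So it suffices to show that the matrix with entries $\binom{\alpha_\gamma}{\beta}$ has determinant $(\det D)^J$. The functions $y\mapsto\binom y\beta$ form a basis of the polynomials of degree at most $m$. On this space, the substitution $y\mapsto\alpha^0+Dy$ has determinant $\prod_{j\le m}\det\mathrm{Sym}^jD=(\det D)^J$. The matrix with entries $\binom\gamma\beta$ is unitriangular, and the claim follows.
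\end{proof}

\subsection{Normed lattices}

\begin{lem}\label{l-lattice}
Let $M$ be a lattice in a normed real vector space of dimension $r\ge1$. Let $v_1,\dots,v_r\in M$ be linearly independent, and suppose that $v_i$ is at distance at most $\tau_i$ from the real span of $v_1,\dots,v_{i-1}$. Then:
\begin{enumerate}
\item $M_\bQ$ is spanned by elements of $M$ of norm at most $r\max_i\tau_i$;
\item $M$ has a nonzero element of norm at most $r(\tau_1\cdots\tau_r)^{1/r}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $b_i\in v_i+\sum_{j<i}\bR v_j$ with $\|b_i\|\le\tau_i$. After subtracting an integral combination of the earlier $v_j$, we can write $v_i=b_i+\sum_{j<i}t_jb_j$ with $|t_j|\le1$. This gives (1). The unit ball contains the convex hull of the $\pm b_i/\tau_i$, whose volume is at least $2^r/(r!\,\tau_1\cdots\tau_r)$ times the covolume of $M$. So (2) follows from Minkowski's theorem.
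\end{proof}

\section{Points of small height}\label{s-small}

In this section we fix a metrized model and show that $\lambda_{\min}$ is almost attained at an algebraic point. We cut down the dimension by small sections, as in \cite{Zha95}. Because we use quotient norms throughout, no extension theorem is needed at the finite places.

\begin{lem}\label{l-descent}
Let $P\subseteq R$ be a homogeneous prime with $\dim\Proj(R/P)\ge1$ and $\lambda(R/P)<\infty$. Then for any $\delta>0$ there is a homogeneous prime $P'\supsetneq P$ with $\lambda(R/P')\le\lambda(R/P)+\delta$.
\end{lem}

\begin{proof}
Write $A=R/P$, $\lambda=\lambda(A)$ and $q=\dim\Proj A$. Suppose that $\lambda(R/P')>\lambda+\delta$ for all $P'\supsetneq P$.

Let $s\in A_l$ be a nonzero integral element, with $l\ge1$ and $\|s\|\le e^{-lt}$. Choose a prime filtration
\[
sA=I_0\subset I_1\subset\dots\subset I_p=A,\qquad I_i/I_{i-1}=(R/P_i)\cdot f_i ,
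\]
where each $f_i$ is homogeneous and integral, and the prime $P_i\supsetneq P$ is its annihilator in $A/I_{i-1}$. By assumption, there is a constant $C$ such that every $(R/P_i)_k$ is spanned by integral elements of norm at most $Ce^{-k(\lambda+\delta)}$.

Since $s$ is not a zero divisor, the ideals $s^jI_i$ filter $A_k$, with successive quotients
\[
s^jf_i\cdot(R/P_i)_{k-jl-\deg f_i}.
\]
By submultiplicativity, $A_k$ has a $\bQ$-basis of integral elements, adapted to this filtration, to which Lemma \ref{l-lattice} applies with
\begin{equation}\label{e-tau}
\tau=C'\exp\big(-jlt-(k-jl)(\lambda+\delta)\big)
\end{equation}
for the elements of index $j$. Here $C'$ does not depend on $j$ or $k$. The average of $jl$ over this basis is
\[
\frac{l}{\dim A_k}\sum_{j\ge1}\dim A_{k-jl}=\frac{k}{q+1}+o(k).
\]

We use this twice. By the definition of $\lambda$, there is an $s$ with $t=\lambda-\delta/2$. Since $q\ge1$, we have $\frac{t+q(\lambda+\delta)}{q+1}>\lambda$. So Lemma \ref{l-lattice}(2), for $k$ large, produces a new $s$ with $t>\lambda$. For this new $s$, Lemma \ref{l-lattice}(1) and \eqref{e-tau} give $\lambda(A)\ge\min\{t,\lambda+\delta\}>\lambda$, a contradiction.
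\end{proof}

\begin{prop}\label{p-small}
Let $t>\lambda_{\min}$. After a finite extension of $F$, there is a point $x\in X(F)$ such that
\[
\frac1d\sum_\sigma\log\|s(x)\|_\sigma\ge-kt
\]
for every $k\ge1$ and every $s\in\Lambda_k$ with $s(x)\ne0$.
\end{prop}

\begin{proof}
The irrelevant ideal $R_{>0}$ has $\lambda(R/R_{>0})=\infty$. So at most $n$ applications of Lemma \ref{l-descent} give a closed point of $X$ whose ideal $P$ satisfies $\lambda(R/P)<t$. Let $F'/F$ be a finite extension over which this point splits into rational points.

We claim that one of them, say $x$, satisfies $\lambda(R_{F'}/P_x)\le t$. Suppose not. A prime filtration of $(R/P)\otimes_FF'$ and Lemma \ref{l-lattice}(1) then show that $(R/P)_k\otimes_FF'$ is spanned by integral elements of norm at most $e^{-kt}$ for $k\gg0$. Apply the maps $v\mapsto\mathrm{Tr}_{F'/F}(bv)$, where $b$ runs over a $\bZ$-basis of $\cO_{F'}$. They preserve integrality, and their norms are bounded independently of $k$. This gives $\lambda(R/P)\ge t$, which proves the claim. We now replace $F$ by $F'$.

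Suppose that $s\in\Lambda_k$ satisfies $\frac1d\sum_\sigma\log\|s(x)\|_\sigma=-kt'$ with $t<t'<\infty$. By Minkowski's theorem, for each $j\ge1$ there is a nonzero $b_j\in\cO_F$ such that $\|b_js(x)^j\|_\sigma\le Ce^{-jkt'}$ for all $\sigma$, where $C$ depends only on $F$. We multiply these elements by a $\bZ$-basis of $\cO_F$, and by finitely many fixed sections that do not vanish at $x$. This shows that, for every large $l$, the space $(R/P_x)_l$ is spanned by integral elements of pointwise norm $O(e^{-lt'})$. As the metrics are smooth and positive, the quotient norm on $(R/P_x)_l$ is at most $e^{o(l)}$ times the pointwise norm, by the existence of peak sections \cite{Tia90}. Hence $\lambda(R/P_x)\ge t'>t$, a contradiction.
\end{proof}

\section{A pointwise estimate for Wronskians}\label{s-wronsk}

This section is purely complex analytic. We fix one embedding $\sigma$ and drop it from the notation. So $X$ is a compact complex manifold, $L$ has a smooth metric of positive curvature, $\omega_X\cong L^{\otimes a}$, and $c_1^n\le\rho\mu$. We write $\|s\|$ for the supremum norm.

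\begin{thm}\label{t-wronsk}
Let $x\in X$. Let $\eps$ be a rational number with $0<\eps<\eps(L,x)$ and $n+1+a\eps>0$. Let $k\to\infty$ with $m=\eps k\in\bZ$. Then, uniformly in $s_1,\dots,s_N\in H^0(X,kL)$,
\[
\log\|W(s_1,\dots,s_N)(x)\|\le\sum_{i=1}^N\log\|s_i\|+J\Big(C_a(\eps)+\frac12\log\rho+o(1)\Big).
\]
\end{thm}

We begin with what Cauchy's inequality gives. Put
\[
b=\frac n2+\frac12\log\frac{\pi^n\rho}{n!}.
\]

\begin{lem}\label{l-cauchy}
There are constants $\theta_0,C>0$, depending on the metric, with the following property. If $m=(n+1)\theta k$ with $0<\theta\le\theta_0$, then for all $s_1,\dots,s_N\in H^0(X,kL)$,
\[
\log\|W(s_1,\dots,s_N)\|\le\sum_i\log\|s_i\|+J\Big(b-\frac n2\log\theta+C\sqrt\theta\Big)+\log N! .
\]
\end{lem}

\begin{proof}
Near any point $p\in X$ there are coordinates $w$ centered at $p$, and a frame of $L$, in which $\phi=\sum|w_j|^2+O(\max|w_j|^3)$. By compactness, the size of the chart and the implied constant can be taken uniform in $p$. Cauchy's inequality on the polydisc of radius $\sqrt\theta$ gives
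\[
\Big|\frac{\partial^\beta s_i}{\beta!}(p)\Big|\le\|s_i\|\,\theta^{-|\beta|/2}\exp\Big(k\theta\Big(\frac n2+C\sqrt\theta\Big)\Big).
\]
At $p$ we have $c_1^n=n!\,\pi^{-n}|\rd w|^2$, so $\|\rd w\|^2=|\rd w|^2/\mu\le\pi^n\rho/n!$. Now expand the determinant in \eqref{e-wlocal}, and use $\sum|\beta|=nJ$ and $Nk\theta=J$.
\end{proof}

The constants $\theta_0$ and $C$ are not under control. The rest of the section removes the dependence on them.

\subsection{The Chebyshev transform}

Fix $x$ and $\eps$ as in Theorem \ref{t-wronsk}, and a rational number $\eps'$ with $\eps<\eps'<\eps(L,x)$. Let $\Omega$ be the interior of $\eps'\Sigma$. Choose coordinates $z$ centered at $x$ and a frame $e$ of $L$, such that $\|e\|=\|\rd z\|=1$ at $x$. For $\alpha\in\bN^n$, define
\[
c_k(\alpha)=\inf\{\log\|s\|\ |\ s\in H^0(X,kL)\text{ has leading term }z^\alpha\}.
\]
For $k\gg0$, this is finite whenever $|\alpha|\le\eps'k$. It is subadditive in $(k,\alpha)$. For small $r>0$, Cauchy's inequality gives
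\begin{equation}\label{e-lower}
c_k(\alpha)\ge|\alpha|\log r-\frac k2\sup_{\max|z_j|\le r}\phi .
\end{equation}
By the subadditive lemma of \cite{WN14}, there is a convex function $c\colon\Omega\to\bR$ such that $c_k(\alpha)/k\to c(y)$ whenever $k\to\infty$ and $\alpha/k\to y\in\Omega$. (That lemma uses only subadditivity and a linear lower bound, so the choice of monomial order plays no role.) In particular, the convergence is uniform on compact subsets of $\Omega$. Subadditivity also gives
\begin{equation}\label{e-fekete}
c_k(\alpha)\ge k\,c(\alpha/k)\qquad\text{if }\alpha/k\in\Omega .
\end{equation}
The function $c$ is bounded above, as one sees by multiplying sections whose leading exponents are the vertices of $k\eps'\Sigma$. By \eqref{e-lower} and $\phi(x)=0$, it is bounded below and
\begin{equation}\label{e-vertex}
\liminf_{y\to0}c(y)\ge0 .
\end{equation}

\subsection{A differential inequality}

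By Alexandrov's theorem, $c$ has a second order Taylor expansion at almost every $y\in\Omega$. We write $H(y)\ge0$ for the Hessian at such a point.

\begin{prop}\label{p-diff}
Suppose that $c$ has a second order expansion at $y\in\Omega$. Then for every positive definite symmetric matrix $B$,
\[
a\,c(y)-\langle\nabla c(y),\one+ay\rangle\le\frac12\tr\big(BH(y)\big)-\frac12\log\det B+b .
\]
\end{prop}

\begin{proof}
Let $\theta>0$ be a small rational number. Let $D$ be an integer matrix nearest to $\theta^{-1/2}B^{1/2}$. As $\theta\to0$ we have $\sqrt\theta D\to B^{1/2}$, so $\det D\ne0$ for small $\theta$. For $u\in\Sigma$, put
\[
\xi(u)=\theta D\big((n+1)u-\one\big).
\]
Then $\xi=O(\sqrt\theta)$ and $\bE\xi=0$. For small $\theta$, the compact set $y+\xi(\Sigma)$ and the point $(y-\theta\one)/(1+a\theta)$ lie in $\Omega$.

Fix such a $\theta$, and let $k\to\infty$ with $m=(n+1)\theta k\in\bZ$. Choose $\alpha^0\in\bZ^n$ with $\alpha^0/k\to y-\theta D\one$, and put $\alpha_\gamma=\alpha^0+D\gamma$ for $|\gamma|\le m$. Then $\alpha_\gamma/k=y+\xi(\gamma/m)+o(1)$. So there are sections $s_\gamma\in H^0(X,kL)$ with leading term $z^{\alpha_\gamma}$ such that
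\[
\frac1{Nk}\sum_\gamma\log\|s_\gamma\|\longrightarrow\bE\,c(y+\xi).
\]
Their Wronskian $W$ has degree $Nk(1+a\theta)$. By Lemma \ref{l-leading}, its leading exponent is $Nk(y-\theta\one+o(1))$. Its leading coefficient has absolute value $|\det D|^J$, since $\|e\|=\|\rd z\|=1$ at $x$. We apply \eqref{e-fekete} to $W$ divided by this coefficient, and we bound $\|W\|$ by Lemma \ref{l-cauchy}. Dividing by $Nk$, and using $J=Nk\theta$ and $\log N!=o(Nk)$, we obtain in the limit
\begin{equation}\label{e-difference}
(1+a\theta)\,c\Big(\frac{y-\theta\one}{1+a\theta}\Big)\le\bE\,c(y+\xi)+\theta\Big(b-\log\big|\det(\sqrt\theta D)\big|+C\sqrt\theta\Big).
\end{equation}

Now let $\theta\to0$. The left hand side of \eqref{e-difference} is
\[
c(y)+\theta\big(a\,c(y)-\langle\nabla c(y),\one+ay\rangle\big)+o(\theta).
\]
The covariance matrix of $(n+1)u$ is $\Gamma=\frac1{n+2}\big((n+1)I-\one\one^{t}\big)$, and $\Gamma\le I$. Since $H(y)\ge0$, we get
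\begin{align*}
\bE\,c(y+\xi)&=c(y)+\frac\theta2\tr\big(B^{1/2}\Gamma B^{1/2}H(y)\big)+o(\theta)\\
&\le c(y)+\frac\theta2\tr\big(BH(y)\big)+o(\theta).
\end{align*}
Finally, $\log|\det(\sqrt\theta D)|\to\frac12\log\det B$. Substituting into \eqref{e-difference} and dividing by $\theta$ finishes the proof.
\end{proof}

\subsection{Averaging over simplices}

We will choose $B$ so that the Hessian term can be integrated by parts. For $u$ in the interior of $\Sigma$, let
\[
Q(u)=\mathrm{diag}(u_1,\dots,u_n)-uu^t .
\]
This is the coefficient matrix of the classical Jacobi (or Wright--Fisher) operator. It is positive definite, with determinant $u_1\cdots u_n(1-|u|)$. Therefore
\begin{equation}\label{e-detQ}
\bE\log\det Q=-(n+1)\ell_n,\qquad\text{where }\ell_n=1+\tfrac12+\dots+\tfrac1n .
\end{equation}

\begin{lem}\label{l-parts}
Let $f$ be a bounded convex function on the interior of $\Sigma$, with almost everywhere Hessian $H_f$. Then $\nabla f$ is integrable, and
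\[
\bE\tr(QH_f)\le\bE\langle\nabla f,(n+1)u-\one\rangle .
\]
\end{lem}

\begin{proof}
On any segment, the total variation of $f$ is at most twice its oscillation. So $\nabla f$ is integrable. On each facet of $\Sigma$, the matrix $Q$ kills the normal vector, and we have $\sum_i\partial_iQ_{ij}=1-(n+1)u_j$. Hence, if $f$ is smooth near $\Sigma$, integration by parts gives equality. If $f$ is convex near $\Sigma$, the inequality follows by mollifying and applying Fatou's lemma. In general, apply this case to $f(\bar u+r(u-\bar u))$, where $\bar u=\one/(n+1)$ and $r<1$. Then change variables and let $r\to1$, using Fatou's lemma on the left and dominated convergence on the right.
\end{proof}

For $0<t<\eps'$, put $\Phi(t)=\bE\,c(tu)$.

\begin{prop}\label{p-average}
We have
\[
\Phi(\eps)\ge-\frac{\eps}{n+1}\Big(C_a(\eps)+\frac12\log\rho\Big).
\]
\end{prop}

\begin{proof}
The function $\Phi$ is convex and bounded, and $\Phi'(t)=\bE\langle\nabla c(tu),u\rangle$. Lemma \ref{l-parts}, applied to $f(u)=c(tu)$, gives
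\[
t\,\bE\tr\big(Q(u)H(tu)\big)\le(n+1)\Phi'(t)-\bE\langle\nabla c(tu),\one\rangle .
\]
We apply Proposition \ref{p-diff} with $y=tu$ and $B=2tQ(u)$, and average over $u$. The terms $\bE\langle\nabla c(tu),\one\rangle$ cancel. By \eqref{e-detQ}, what remains is
\[
(n+1+at)\Phi'(t)-a\Phi(t)\ge g(t):=\frac n2\log(2t)-\frac{n+1}2\,\ell_n-b .
\]
For $t\le\eps$, this says that the derivative of $\Phi(t)/(n+1+at)$ is at least $g(t)/(n+1+at)^2$. By \eqref{e-vertex} we have $\Phi(0+)\ge0$, so
\[
\Phi(\eps)\ge(n+1+a\eps)\int_0^\eps\frac{g(t)\,\rd t}{(n+1+at)^2}.
\]
Write $g(t)=g(\eps)-\frac n2\log(\eps/t)$. A primitive of $(n+1+at)^{-2}$ is $\frac{t}{(n+1)(n+1+at)}$. Integrating by parts, we get
\begin{align*}
\Phi(\eps)&\ge\frac{\eps}{n+1}\,g(\eps)-\frac{n}{2(n+1)}\int_0^\eps\frac{n+1+a\eps}{n+1+at}\,\rd t\\
&\ge\frac\eps{n+1}\Big(g(\eps)-\frac n2-\frac{a_+\eps}2\Big).
\end{align*}
It remains to evaluate
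\[
\frac n2-g(\eps)=\frac{(n+1)\ell_n-\log n!}2+n+\frac n2\log\frac\pi2-\frac n2\log\eps+\frac12\log\rho .
\]
We have $(n+1)\ell_n-\log n!\le2n$. Indeed, equality holds for $n=1$, and passing from $n$ to $n+1$ increases the left hand side by $1+\ell_{n+1}-\log(n+1)\le2$. Since $2+\frac12\log\frac\pi2<\frac94$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-wronsk}]
Let $\|\cdot\|_2$ be the $L^2$-norm on $H^0(X,kL)$ for a smooth volume form of mass one. Then $\|s\|_2\le\|s\|\le e^{o(k)}\|s\|_2$. Consider the orthogonal complement of the space of sections vanishing to order greater than $m$ at $x$. By Gram--Schmidt, it has an orthonormal basis $(e_\alpha)_{|\alpha|\le m}$ such that $e_\alpha$ has leading exponent $\alpha$. The leading coefficient of $e_\alpha$ has absolute value at most $e^{-c_k(\alpha)+o(k)}$, and the matrix of the $m$-jets of the $e_\alpha$ is triangular. By Hadamard's inequality,
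\[
\log\|W(s_1,\dots,s_N)(x)\|\le\sum_i\log\|s_i\|-\sum_{|\alpha|\le m}c_k(\alpha)+o(Nk).
\]
We use \eqref{e-fekete} when all coordinates of $\alpha$ are positive, and \eqref{e-lower} for the remaining $o(N)$ exponents. Since $c$ is bounded and continuous, this gives $\sum_\alpha c_k(\alpha)\ge Nk\,\Phi(\eps)-o(Nk)$. As $J=Nk\eps/(n+1)$, we conclude by Proposition \ref{p-average}.
\end{proof}

\section{Positivity of the CM height}

We now combine the results of the last two sections.

\subsection{Small sections with independent jets}

\begin{lem}\label{l-basis}
Let $x\in X(F)$, let $0<\eps<\eps(L)$ be rational, and let $T=T(L)$. Let $\lambda<\lambda_{\min}$ and $\lambda\le t<\lambda_{\max}$. Then, as $k\to\infty$ with $m=\eps k\in\bZ$, there are $s_1,\dots,s_N\in\Lambda_k$ whose $m$-jets at $x$ are linearly independent over $F$, and such that
\[
\sum_{i=1}^N\log\|s_i\|\le-Nk\lambda-J\Big(\frac{t-\lambda}{T}+o(1)\Big).
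\]
\end{lem}

\begin{proof}
Fix a nonzero $f\in\Lambda_l$ with $l\ge1$ and $\|f\|\le e^{-lt}$. For $0\le j\le m/(Tl)$, let $E_j$ be the image of $f^jR_{k-jl}$ in the space of $m$-jets at $x$. These spaces decrease with $j$.

Since $\eps<T$, the degree $k-jl\ge(1-\eps/T)k$ tends to infinity. So $R_{k-jl}$ generates the jets of order $\lfloor\eps(k-jl)\rfloor\ge\lfloor m-jTl\rfloor$. Moreover $\ord_xf^j\le jTl$. Hence
\[
\dim E_j\ge\binom{\lfloor m-jTl\rfloor+n}{n}.
\]
In particular, $E_0$ is the whole jet space, and
\[
\sum_{j\ge1}\dim E_j\ge(1+o(1))\frac{Nm}{(n+1)Tl}=(1+o(1))\frac{J}{Tl}.
\]
The space $E_j$ is spanned by jets of elements of $\Lambda_k$ of norm at most $\exp(-k\lambda-jl(t-\lambda))$. We choose the $s_i$ among such elements, starting with a basis of the smallest $E_j$ and extending it step by step to a basis of $E_0$.
\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{t-hn}]
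By continuity, we may assume that $\eps<\eps(L)$ and that $\eps$ is rational. If $a=-1$, then $\eps(L)\le n+1$, because a Fano manifold contains a curve of anticanonical degree at most $n+1$ by Mori's theorem. So $n+1+a\eps>0$ in all cases. Put
\[
\Theta=C_a(\eps)+\frac1{2d}\sum_\sigma\log\rho_\sigma .
\]
Fix real numbers $\lambda<\lambda_{\min}<\lambda'$ and $\lambda\le t<\lambda_{\max}$. Extending $F$ does not change $\Theta$, and it does not decrease $\lambda_{\min}$ or $\lambda_{\max}$. So we may assume that there is a point $x\in X(F)$ satisfying the conclusion of Proposition \ref{p-small} for the number $\lambda'$.

Let $s_1,\dots,s_N$ be given by Lemma \ref{l-basis}. Their Wronskian $W$ lies in $\Lambda_{Nk+aJ}$, and $W(x)\neq0$. We bound $W(x)$ from below by Proposition \ref{p-small}, and from above by Theorem \ref{t-wronsk} at each $\sigma$:
\[
-(Nk+aJ)\lambda'\le\frac1d\sum_\sigma\log\|W(x)\|_\sigma\le-Nk\lambda+J\Big(\Theta-\frac{t-\lambda}{T(L)}+o(1)\Big).
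\]
Dividing by $J=Nk\eps/(n+1)$ and letting $k\to\infty$, we get
\[
\frac{t-\lambda}{T(L)}\le a\lambda'+\Theta+\frac{n+1}{\eps}(\lambda'-\lambda).
\]
Now let $\lambda$ and $\lambda'$ tend to $\lambda_{\min}$, and let $t$ tend to $\lambda_{\max}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cy}]
Let $\cX$ be a normal projective model, over a finite extension that we again call $F$. We must bound $h(\cX)$ from below. Let $F'/F$ be finite, and let $\cX'$ be the normalization of $\cX\otimes\cO_{F'}$. The trace map embeds $H^0(\cX',\omega_{\cX'/\cO_{F'}})$ into $H^0(\cX,\omega_{\cX/\cO_F})\otimes\cO_{F'}$, so $h(\cX')\le h(\cX)$. By the reduced fiber theorem \cite{BLR95}, we may therefore assume that the fibers of $\cX$ are geometrically reduced. After a further extension, we may also assume that $H^0(\cX,\omega_{\cX/\cO_F})$ is free, with generator $\eta$.

Let $\cU\subseteq\cX$ be the open set where $\cX$ is smooth over $\cO_F$ and $\eta$ does not vanish. It contains $X$. It also meets every fiber: if $\eta$ vanished along all components of the reduced fiber over $\fp$, then $\eta$ would lie in $\fp H^0(\cX,\omega_{\cX/\cO_F})$. Since $\cU$ is regular, $L$ extends to a line bundle $\cL$ on $\cU$. By Yau's theorem \cite{Yau78}, each $L_\sigma$ has a smooth metric whose curvature is a Ricci-flat K\"ahler form.

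Trivializing $\omega_{\cU/\cO_F}$ by $\eta$, we obtain a metrized model of sign $0$ with $\mu_\sigma=|\eta|^2$. By \eqref{e-ke},
\[
\frac1{2d}\sum_\sigma\log\rho_\sigma=\frac12\log(L^n)-\frac1d\sum_\sigma\log\|\eta\|_\sigma=\frac12\log(L^n)+h(\cX).
\]
Theorem \ref{t-hn} now gives
\[
h(\cX)+\frac94\,n+\frac12\log\frac{(L^n)}{\eps(L)^n}\ \ge\ \frac{\lambda_{\max}-\lambda_{\min}}{T(L)}\ \ge\ 0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-cy}]
An ample and globally generated line bundle has $\eps(L)\ge1$, which gives (1). A Calabi--Yau complete intersection of degrees $d_i$ satisfies $\sum(d_i-1)=n+1$. Its degree is therefore at most $2^{n+1}$, and $\frac94n+\frac{n+1}2\log2\le3n$. This gives (2). By \cite{AS95}, $qL$ is globally generated for $q=\frac{n(n+1)}2+1\le\frac{(n+1)^2}2$. So $\eps(L)\ge2/(n+1)^2$, and (3) follows from $e^{9/4}/\sqrt2<7$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t-can} and \ref{t-fano}]
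Let $\cU$ be the smooth locus of $\cX$ over $\cO_F$. Its complement has codimension at least two. So we obtain a metrized model of sign $\pm1$ with $\Lambda_k=H^0(\cX,k\cL)$. By \eqref{e-ke} we have $\rho_\sigma=(L^n)$. The arithmetic Hilbert--Samuel theorem (see \cite{Zha95}) and Minkowski's second theorem give
\[
\lambda_{\min}\le\widehat h(\overline\cL)\le\lambda_{\max}.
\]

We also have $\inf h_{\overline\cL}=\lambda_{\min}$. Indeed, evaluating small sections that do not vanish at $x$ shows that $h_{\overline\cL}(x)\ge\lambda_{\min}$. Conversely, let $x$ be as in Proposition \ref{p-small}. For sufficiently divisible $k$, the restriction of $k\cL$ to the section of $\cX$ through $x$ is generated by a single $s\in\Lambda_k$. Then $k\,h_{\overline\cL}(x)=-\frac1d\sum_\sigma\log\|s(x)\|_\sigma\le kt$.

For $L=K_X$, Theorem \ref{t-hn} reads
\[
0\le\widehat h(\overline\cL)-\lambda_{\min}\le T(L)\,(\lambda_{\min}+C).
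\]
Hence $0\le\lambda_{\min}+C\le\widehat h(\overline\cL)+C\le(1+T(L))(\lambda_{\min}+C)$, which is Theorem \ref{t-can}. For $L=-K_X$, it reads
\[
\lambda_{\min}+\frac{\widehat h(\overline\cL)-\lambda_{\min}}{T(L)}\le\frac94\,n+\frac12\log\frac{(L^n)}{\eps(L)^n},
\]
which is Theorem \ref{t-fano}.
\end{proof}

\begin{expl}\label{e-fermat}
Let $q=n+2$, and let $\cX\subseteq\bP^{n+1}_\bZ$ be the Fermat hypersurface of degree $q$. Its dualizing sheaf is generated by the residue form $\eta$. In the affine coordinates $u_i=x_i^q$, the complex Dirichlet integral gives
\[
\|\eta\|^2=\frac{\pi^n}{q^{n+1}}\Big(\frac{\Gamma(1/q)}{\Gamma(1-1/q)}\Big)^{q}
=\pi^nq\,\Big(\frac{\Gamma(1+1/q)}{\Gamma(1-1/q)}\Big)^{q}.
\]
The last factor has a positive limit as $q\to\infty$. Normalizing $\cX$ does not increase the height, so $\hF(X)\le-\frac n2\log\pi+O(1)$. Together with Corollary \ref{c-cy}(1), this shows that the infimum of the Faltings heights of smooth Calabi--Yau hypersurfaces of dimension $n$ lies between $-\frac94n-\frac12\log(n+2)$ and $-0.57\,n+O(1)$.
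\end{expl}

\end{document}
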